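# Borel–Smith functions and free actions on a product of two spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite groups that act freely on finite complexes homotopy equivalent to $S^n\times S^m$ for infinitely many pairs $(n,m)$. They are the groups of rank at most two that do not $p'$-involve $\mathrm{Qd}(p)$ for any odd prime $p$. The new half is a finiteness theorem: if $\mathrm{Qd}(p)$ is $p'$-involved, then $n$ and $m$ are bounded in terms of $p$ alone. For $n\le m$ we prove two inequalities,
$$n\le C\log m\qquad\text{and}\qquad \log m\le C(\log n)^2 .$$
The first comes from a differential equation on the Lubin–Tate disc. The second is a quantitative form of the Borel–Smith relation.

**Contents.** 1. Introduction. 2. Free actions in general. 3. Lifting ideals of $k$-invariants. 4. Differentiating on the Lubin–Tate disc. 5. Bounding the smaller sphere. 6. Bounding the larger sphere. 7. The Main Result.

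## 1. Introduction

In [Sw], Swan showed that a finite group acts freely on a finite complex homotopy equivalent to a sphere exactly when it has rank at most one. Here the rank is the largest rank of an elementary abelian subgroup. Benson and Carlson [BC] conjectured that a group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres. For two spheres, Heller [He] had shown that rank at most two is necessary.

The existence problem in rank two was treated in several steps. Adem and Smith [AS] reduced it to finding an action on one sphere with isotropy of rank one. Jackson [Ja] then obtained free actions for all rank two groups that do not $p'$-involve
$$\mathrm{Qd}(p)=(C_p\times C_p)\rtimes SL_2(p)$$
for any odd $p$; see also [HY1]. A group $G$ *$p'$-involves* $\mathrm{Qd}(p)$ if $H/K\cong \mathrm{Qd}(p)$ for some $K\trianglelefteq H\le G$ with $|K|$ prime to $p$.

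For $\mathrm{Qd}(p)$ the method fails, because local Borel–Smith functions do not glue. (Gluing problems for these functions, and their relation to endo-trivial modules, are studied by Coşkun [Co].) The first sphere would have a dimension function with values $2(p+1)a$, $2a$, $0$ on elementary abelian $p$-subgroups of rank $0,1,2$. The Borel relation for $P/Z(P)$, with $P$ a Sylow $p$-subgroup, would then force the negative value $-2a/p$ at $P$. This obstruction is due to Ünlü [Ün]. Okay and Yalçın [OY] extended it to spherical fibrations, and they also excluded free actions on $S^n\times S^n$. An action on a product need not fibre over an action on one sphere, so these results leave the case $n\neq m$ open; see [HY2].

The purpose of this paper is to prove that Jackson's condition is necessary outside a finite range of dimensions, with no assumption on the form of the action. Our main result, Theorem 7.2, says that the following are equivalent for a finite group $G$:

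1. $G$ acts freely on a finite complex homotopy equivalent to $S^n\times S^m$ for infinitely many pairs $(n,m)$.
2. $G$ has rank at most two and does not $p'$-involve $\mathrm{Qd}(p)$ for any odd prime $p$.

We do not decide which of the finitely many remaining pairs occur for $\mathrm{Qd}(p)$.

To obtain this, suppose that $G$ $p'$-involves $\mathrm{Qd}(p)$ and that $n\le m$. In Section 5 we prove, as Theorem 5.1, that
$$n\le C\log m .$$
The $k$-invariants of the action generate an ideal, as in the work of Oliver [Ol] and of Rüping, Stephan and Yalçın [RSY]. We lift it to a ring of Drinfeld level structures, where cohomology operations produce a differential equation. The idea that Brown–Peterson operations exclude infinite families allowed by the Steenrod algebra goes back to Minami [Mi].

In Section 6 we prove, as Theorem 6.1, that
$$\log m\le C(\log n)^2 .$$
Following [OY], we study the fixed points of $Z(P)$ on the first sphere by Lannes' theory. That sphere now exists only in a range of degrees, so its fixed points exist only approximately. The main point is that $O((\log n)^2)$ stages of approximation already give a contradiction. The divisibility responsible for this is a relative of James periodicity, and of the familiar condition $p^{i-1}\mid j$ for invariance of the ideal $(p^i,v_1^j)$.

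Sections 2–4 contain the setup common to both inequalities.

## 2. Free actions in general

Throughout, $p$ is an odd prime, $\mathbb F=\mathbb F_p$, and cohomology has coefficients in $\mathbb F$ unless indicated. We write $v$ for the valuation with $v(p)=1$. Constants $C$ depend only on $p$. For $V\cong C_p\times C_p$ we write
$$H^*(V)=\Lambda(\omega_1,\omega_2)\otimes S,\qquad S=\mathbb F[x,y],\qquad L=x^py-xy^p .$$
The *degree* of a form in $S$ is its polynomial degree. Integral cohomology of positive degree embeds in $H^*(V)$, and its even part is contained in $S$.

Let $X$ be a finite-dimensional free $G$-CW-complex with a ring isomorphism
$$H^*(X;\mathbb Z_{(p)})\cong H^*(S^n\times S^m;\mathbb Z_{(p)}),\qquad 1\le n\le m .$$
Let $\tilde X$ be its unreduced suspension, with the inclusion $S^0\to\tilde X$.

**Lemma 2.1.** *Suppose that $V\le G$ acts trivially on $H^*(X;\mathbb Z_{(p)})$. Then $n=2d-1$ and $m=2b-1$ are odd. The generators of $H^*(X)$ transgress to coprime forms $f,g\in S$ of degrees $d,b$, and $H_V^*(X)=H^*(V)/(f,g)$.*

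*Proof.* Let $\alpha,\beta$ be the generators, and let $f$ be the transgression of $\alpha$. Since the action is free, $H_V^*(X)$ is finite-dimensional and the cochain complex $N$ of $X$ has zero Tate cohomology.

Suppose $n<m$. Put $N_1=\tau_{\le n}N$ and $N_2=\tau_{\ge m}N$. The complex $N_1$ has two cohomology groups and $k$-invariant $f$. The cup product identifies $N_2$ with the shifted dual of $N_1$, so $N_2\simeq N_1[-m]$. Hence
$$\hat H^{i+1}(V;N_1)\cong\hat H^i(V;N_2)\cong\hat H^{i-m}(V;N_1),$$
and these groups have bounded dimension. In large degrees they contain $H^*(V)/(f)$, so $f$ is not nilpotent. As $f$ is integral, $n$ is odd and $f$ is a non-zero element of $S$.

In the spectral sequence over $\mathbb Z_{(p)}$, a differential $\beta\mapsto c\alpha$ would satisfy $cf=0$. So $c=0$, and $\beta$ transgresses to an integral class $g$. The ring $H^*(V)/(f,g)$ survives modulo $p$, so it is finite-dimensional. Thus $g\in S$ is prime to $f$, and the spectral sequence is that of a Koszul complex.

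If $n=m$, both generators transgress. They cannot both transgress to zero, since row $n$ would survive. If $n$ were even, the relations $\alpha^2=\beta^2=0$ would force just that. So we may assume $0\ne f\in S$, and we finish as before. ∎

Now suppose that $G$ $p'$-involves $\mathrm{Qd}(p)$. Passing to a subgroup, we assume from here until Section 7 that $G/K=\mathrm{Qd}(p)$, where $K$ is a $p'$-group, and that $G$ is generated by $p$-elements.

A Sylow $p$-subgroup $P$ is extraspecial of order $p^3$ and exponent $p$. Let $V\le P$ map onto the translation subgroup of $\mathrm{Qd}(p)$. By the Frattini argument, normalizers of $p$-subgroups of $G$ map onto the corresponding normalizers in $\mathrm{Qd}(p)$. In particular $N_G(V)$ induces $\Gamma=SL_2(p)$ on $V$.

The group $G$ acts trivially on $H^*(X;\mathbb Z_{(p)})$, except possibly when $n=m$ and $p=3$, where the image has order at most $3$. Since $\Gamma$ is irreducible on $V$, the subgroup $V$ always acts trivially, and Lemma 2.1 applies. A $2$-element inducing $-1\in\Gamma$ fixes $f$, and fixes $g$ modulo $f$. Hence **$d$ and $b$ are even**.

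## 3. Lifting ideals of $k$-invariants

In this section and the next, $V$ is any group $C_p\times C_p$. Let $\mathrm{BP}$ be the $p$-completed Brown–Peterson spectrum, with logarithm $\sum\ell_jt^{p^j}$; see [Ra]. Then
$$\mathrm{BP}^*(V)=\mathrm{BP}^*[[x,y]]/([p](x),[p](y)).$$
The Quillen operation $r_j$ dual to $t_j$ is a derivation of degree $2(p^j-1)$. It acts on coefficients as $\partial/\partial\ell_j$. We write $F^k$ for the mod $p$ Adams filtration.

A *$V$-spectrum* $T$ is a bounded below spectrum with a $V$-action and with mod $p$ cohomology of finite type. We write $h_V^*(T)=h^*(T_{hV})$.

Let $\mathfrak a\subset S$ be a homogeneous ideal. An *$\mathfrak a$-tower of length $l$* is a diagram of $V$-spectra
$$T_0\leftarrow T_1\leftarrow\cdots\leftarrow T_l\leftarrow S^0$$
with the following properties. Each induced map $\epsilon:H_V^*(T_r)\to H^*(V)$ has image $\mathfrak aH^*(V)$, and for $r<l$ its kernel dies in $H_V^*(T_{r+1})$. For example, by Lemma 2.1 the constant tower $\tilde X$ is an $(f,g)$-tower of any length.

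**Proposition 3.1.** *Let $f_1,f_2$ be coprime forms of positive even degrees $d_1,d_2$. Given an $(f_1,f_2)$-tower of length $2k$, there are $e_i\in\mathrm{BP}^{2d_i}(V)$, reducing to $f_i$, such that*
$$r_je_i\in(e_1,e_2)+F^k\qquad\text{for all }i,j.$$
*Moreover:*

*(a) If $\theta\in \mathrm{BP}^{2d_1}_V(T_0)$ and $\epsilon(\theta)$ reduces to $f_1$, we may take $e_1=\epsilon(\theta)$.*

*(b) For the constant tower $\tilde X$, we also have $\gamma e_i\in(e_1,e_2)+F^k$ for all $\gamma\in N_G(V)$.*

*Proof.* Let $h_i$ be the quotient of $\mathrm{BP}$ by the $i$-th term of its canonical Adams tower. The $h_i$ are $\mathrm{BP}$-modules, and the operations $r_j$ act on them. The Adams spectral sequence has
$$E_2(T)=\operatorname{Ext}_{\Lambda(Q_0,Q_1,\dots)}(\mathbb F,H_V^*(T)).$$
Put $\mathfrak a=(f_1,f_2)$. Each map $E_2(T_r)\to E_2(T_{r+1})$ factors through the corresponding Ext group $E_2(\mathfrak a)$ of the module $\mathfrak aH^*(V)$.

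*Step 1: computing $E_2(\mathfrak a)$.* This group is the Koszul homology $H_*(\mathfrak a)$ of the two elements
$$\phi(x)=\sum_{i\ge0}v_ix^{p^i},\qquad \phi(y)=\sum_{i\ge0}v_iy^{p^i}$$
on the degreewise completion of $\mathfrak a[v_0,v_1,\dots]$. They form a regular sequence on $S[v_0,v_1,\dots]$. Hence $H_2(\mathfrak a)=0$ and $H_1(\mathfrak a)\cong H_2(S/\mathfrak a)$.

By induction on the highest power of $v_0$, an element of $(S/\mathfrak a)[v_0,v_1,\dots]$ killed by $\phi(x)$ and $\phi(y)$ has coefficients in the socle. The socle has polynomial degree $d_1+d_2-2$, and each $|v_i|$ is divisible by $4$. Therefore:

- the odd part of $E_2(\mathfrak a)$ lies in cohomological degrees congruent to $3$ modulo $4$;
- the even part is generated by $f_1,f_2$ over $E_2(S^0)$.

The spectral sequence for $S^0$ is concentrated in even degrees, so it collapses. Thus $F^k\mathrm{BP}^*(V)$ consists of the series in monomials containing at least $k$ factors from $p,v_1,v_2,\dots$.

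*Step 2: lifting the generators.* The class $f_i$ defines an element of $E_2^0(T_1)$, which lifts to $(h_2)^{2d_i}_V(T_1)$. Suppose we have a lift to $(h_{r+1})^{2d_i}_V(T_r)$. Allowing a change in its last layer, the obstruction to lifting it further lies in $E_2^{r+1}(T_r)$, in degree $2d_i+1\equiv1\pmod 4$. By Step 1 it dies on $T_{r+1}$. We obtain lifts $\theta_i\in(h_{k+1})_V^{2d_i}(T_k)$. In case (a), take $\theta_1$ to be the image of $\theta$.

*Step 3: generation.* We claim that any even class $c\in(h_{k+1})^*_V(T_k)$ becomes a $\mathrm{BP}^*(V)$-linear combination of $\theta_1,\theta_2$ in $(h_k)^*_V(T_{2k})$.

Suppose that $c$ vanishes in $h_i$-cohomology, with $i<k$. Its leading term in $E_1^i$ is a cycle, since $c$ is defined in $h_{i+2}$-cohomology. One stage later, the class of this cycle is a combination of $f_1,f_2$ with coefficients in $E_2^i(S^0)$. Lift the coefficients to $F^i\mathrm{BP}^*(V)$ and subtract the corresponding combination of $\theta_1,\theta_2$. The difference vanishes in $h_{i+1}$-cohomology. After $k$ such steps the claim follows.

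The same argument for $S^0$, with the single generator $1$, shows that the image of $\epsilon(\theta_i)$ in $h_k^*(V)$ comes from some $e_i\in\mathrm{BP}^*(V)$. Apply the claim to $c=r_j\theta_i$, or in case (b) to $c=\gamma\theta_i$, and then apply $\epsilon$. ∎

## 4. Differentiating on the Lubin–Tate disc

Put
$$\kappa=p^2-1,\qquad \rho_0=\frac p{p+1},\qquad A=\mathbb Z_p[[u]].$$
Specialize the Hazewinkel generators by $v_1=u$, $v_2=1$ and $v_i=0$ for $i>2$. This gives a universal deformation of a formal group of height two, with
$$\ell_1=\frac up,\qquad \ell_2=\frac1p+\frac{u^{p+1}}{p^2},\qquad p^j\ell_j\in\mathbb Z[u].$$

Let $R$ be its ring of level $p$ structures. By Drinfeld [Dr, §4], $R$ is a regular local ring with maximal ideal $\mathfrak m=(x,y)$. It is finite and flat over $A$, and $R[1/p]$ is Galois over $A[1/p]$ with group $GL_2(p)$. The Weierstrass polynomial of $[p](t)/t$ is the product of the factors $t-z$, where $z$ runs over the non-zero $\mathbb F$-linear combinations of $x,y$ in the formal group.

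Thus $\operatorname{gr}R=S$. We write $\nu$ for the $\mathfrak m$-adic valuation, extended to $R[1/p]$. The ring $R$ is $\mathbb Z/\kappa$-graded, with $\deg x=\deg y=1$ and $\deg u=1-p$. A non-zero homogeneous element $r$ has $\nu(r)\equiv\deg r\pmod\kappa$.

There is a natural $GL_2(p)$-equivariant map $\pi:\mathrm{BP}^*(V)\to R$. By the description of $F^k$ in Section 3,
$$\pi\big(F^k\mathrm{BP}^{2t}(V)\big)\subset\mathfrak m^{t+k}\qquad(t\ge0),\tag{4.1}$$
and these elements are homogeneous of degree $t$.

A *point* is a continuous homomorphism $\chi:R\to\overline{\mathbb Q}_p$. For $0<\rho\le\rho_0$, let $v_\rho(r)$ be the infimum of $v(\chi r)$ over the points with $v(\chi u)\ge\rho$.

**Lemma 4.1.**

*(a) The initial form of $p$ is a scalar multiple of $L^{p-1}$. We have $R^\Gamma=\mathcal O[[u]]$, where $\mathcal O=\mathbb Z_p[\varpi]$, $\varpi^{p-1}\in p\mathbb Z_p^\times$, and $\varpi$ is homogeneous. Here $\nu(\varpi)=p+1$ and $\nu(u)=p^2-p$.*

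*(b) We have $v_\rho(\mathfrak m^k)\ge k\rho/(p^2-p)$, and $\nu=\kappa v_{\rho_0}$ on $R[1/p]$.*

*Proof.* (a) Compare the two lowest coefficients of the Weierstrass polynomial. Up to scalars, the initial forms of $p$ and $u$ are the Dickson invariants $L^{p-1}$ and $Q$, the latter of degree $p^2-p$.

Let $\Delta$ be the product of one non-zero torsion point from each of the $p+1$ lines. The group $\mathbb F^\times$ acts on torsion points through roots of unity, so $\Delta$ is $\Gamma$-invariant. Also $\Delta^{p-1}$ is $p$ times a unit of $A$ of degree zero. Dividing $\Delta$ by a suitable unit of $A$ gives $\varpi$. Since $S^\Gamma=\mathbb F[L,Q]$, completeness gives $R^\Gamma=\mathcal O[[u]]$.

(b) The Weierstrass polynomial is a polynomial in $t^{p-1}$. Its constant term lies in $(p)$, and its other non-leading coefficients lie in $(p,u)$. So, at a point with $v(\chi u)\ge\rho$,
$$\kappa v(\chi x)\ge\min\{1,\ \rho+(p-1)v(\chi x)\},$$
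and likewise for $y$. This gives the first assertion, and hence $\nu\le\kappa v_{\rho_0}$.

For the converse, choose $c\in\overline{\mathbb F}_p$ such that neither $L$ nor the initial form of $r$ vanishes at $(1,c)$. After an unramified extension, the quotient of $R$ by $y-\tilde cx$, with $\tilde c$ a lift of $c$, is a discrete valuation ring with uniformizer $x$. It gives a point with $v(\chi u)\ge\rho_0$ and $v(\chi r)=\nu(r)/\kappa$. ∎

The derivation $\partial=d/du$ extends uniquely to $R[1/p]$, and it commutes with $\Gamma$. We have $[p]'(x)=p\log'(x)$, where $\log'(x)$ is a unit. Differentiating $[p](x)=0$ therefore shows that $p\partial$ preserves $R$ and each $\mathfrak m^k$.

**Lemma 4.2.** *For $e\in\mathrm{BP}^{2t}(V)$, $t\geq 0$ and $J\ge2$,*
$$p^J\partial(\pi e)\equiv\sum_{j\le J}p^J(\partial\ell_j)\,\pi(r_je)\pmod{\mathfrak m^{t+p^J}} .$$

*Proof.* By (4.1), $\pi(r_je)\in\mathfrak m^{t+p^j-1}$. So the series $\sum_j(\partial\ell_j)\pi r_j$ converges at every point, and defines there a derivation that is continuous in $x,y$. By the chain rule it agrees with $\partial\pi$ on $\mathrm{BP}^*$. The relations $[p](x)=[p](y)=0$ then force agreement on $x$ and $y$, because $[p]'(x)$ and $[p]'(y)$ do not vanish.

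After multiplication by $p^J$, a term with $j>J$ has
$$\nu\ge t+p^j-1-\kappa(j-J)\ge t+p^J .$$
Now apply Lemma 4.1(b). ∎

**Lemma 4.3.** *Let $e\in\mathrm{BP}^{2a}(V)$ reduce to a form prime to $L$, with $a>0$. Put $I=(p^M,\pi e)$, and suppose $\pi(r_je)\in I$ for all $j$. If $J\ge2$ and $p^J\ge\kappa M$, then $M\le J+v(a)$.*

*Proof.* The initial forms of $p^M$ and $\pi e$ are coprime. Hence $\mathfrak m^{a+\kappa M-1}\subset I$, and $R/I$ is a free $\mathbb Z/p^M$-module of rank $\kappa a$. By Lemma 4.2, $p^J\partial$ acts on this module. Its commutator with multiplication by $u$ is $p^J$. Taking traces gives $p^J\kappa a\equiv0\pmod{p^M}$. ∎

## 5. Bounding the smaller sphere

We return to the action of $G$ on $X$.

**Theorem 5.1.** *There is a constant $C$ such that $n\le C\log m$.*

*Proof.* Let $J\ge2$ be minimal with $p^J>b+d$, and put $\mathcal D=p^J\partial$. We assume that $d/J$ exceeds a sufficiently large constant depending on $p$, and derive a contradiction.

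Apply Proposition 3.1 to $\tilde X$ with $k=b+d$. Write $e_1,e_2$ also for the images in $R$, and put
$$I=(e_1,e_2),\qquad N=b+d-1.$$
Then $\operatorname{gr}(R/I)=S/(f,g)$, and $\mathfrak m^N\subset I\subset\mathfrak m^d$.

*Step 1: a class in local cohomology.* Consider the generalized fraction
$$\sigma=\begin{bmatrix}1\\ e_1,\ e_2\end{bmatrix}\in H^2_{\mathfrak m}(R),$$
whose annihilator is $I$. For $\xi\in H^2_{\mathfrak m}(R)$, let $\operatorname{ord}\xi$ be the least $i\geq 0$ with $\mathfrak m^i\xi=0$. The ring $S/(f,g)$ is Gorenstein with socle degree $N-1$. Hence
$$\operatorname{ord}(r\sigma)=N-\nu(r)\quad\text{if the initial form of $r\in R$ is not in $(f,g)$.}\tag{5.1}$$
This applies in particular when $\nu(r)<d$.

A trace $\xi=\sum_{\gamma\in\Gamma}\gamma\xi'$ comes from the local cohomology of $\mathcal O[[u]]$. It can therefore be written as a finite sum
$$\xi=\sum_{i\ge1}\alpha_iu^{-i},\qquad \alpha_i\in\mathcal O[1/p]/\mathcal O.$$
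Apply (5.1) with large powers of $\varpi,u$ as the parameters, using that $S$ is free over $\mathbb F[L,Q]$. For $\xi\ne0$ we get
$$\operatorname{ord}\xi=\max_{\alpha_i\ne0}\big(i\nu(u)-\nu(\alpha_i)\big)-1 .$$
If $\operatorname{ord}\xi\le N$, then every $i$ that occurs is less than $p^J$. Since $\math D\xi=-\sum p^Ji\,\alpha_iu^{-i-1}$, it follows that
$$\operatorname{ord}(p^{2J}\xi)\le\operatorname{ord}(\mathcal D\xi).\tag{5.2}$$
We shall construct a trace that violates (5.2).

*Step 2: the equations for $\sigma$.* By Proposition 3.1, (4.1) and Lemma 4.2, both $\Gamma$ and $\mathcal D$ preserve $I$. The error terms in those statements lie in $\mathfrak m^{d+N}\subset\mathfrak m^dI$.

The transformation law for generalized fractions gives
$$\gamma\sigma=c_\gamma\sigma,\qquad \mathcal D\sigma=-p^J\tau\sigma .$$
Here $c_\gamma$ is the inverse determinant of a matrix expressing the $\gamma e_i$ in terms of $e_1,e_2$, and $p^J\tau$ is the trace of a matrix expressing the $\mathcal De_i$. We choose these matrices homogeneous. Then $c_\gamma$ has degree $0$, the element $\tau$ has degree $p-1$, and
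$$\tau\equiv\sum_{j\le J}(\partial\ell_j)\tau_j\pmod{p^{-J}\mathfrak m^d},\qquad \tau_j\in\mathfrak m^{p^j-1}.$$
The last inclusion holds because $\tau_j$ is a trace coming from $\mathrm{BP}^{2(p^j-1)}(V)$.

We have $v_{1/2}(\partial\ell_j)\ge-1$ for $j=1,2$, and $v_{1/2}(\partial\ell_j)\ge-j$ in general. For $j\geq 3$ we also have $(p^j-1)/(2p(p-1))>j-1$. Lemma 4.1(b) therefore gives
$$v_{1/2}(\tau)>-1.\tag{5.3}$$
Since the annihilator of $\sigma$ lies in $\mathfrak m^d$,
$$c_{\gamma\gamma'}\equiv c_\gamma\,\gamma(c_{\gamma'})\pmod{\mathfrak m^d},\qquad \tau-\gamma\tau\equiv\frac{\partial c_\gamma}{c_\gamma}\pmod{p^{-J}\mathfrak m^d}.\tag{5.4}$$

*Step 3: making the equation invariant.* The group $\Gamma$ has no non-trivial character with values in $\mathbb F^\times$. So $c_\gamma\in1+\mathfrak m$, and by homogeneity $c_\gamma\in1+\mathfrak m^\kappa$.

As $\kappa\equiv-1\pmod p$, the module $S_\kappa$ is free over a Sylow $p$-subgroup of $\Gamma$. Thus $H^1(\Gamma,S_\kappa)=0$. Multiplying $e_1$ by a degree zero unit in $1+\mathfrak m^\kappa$, and using homogeneity again, we arrange that
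$$c_\gamma\in1+\mathfrak m^{2\kappa}.$$
This changes $\tau$ by an element of $p^{-1}\mathfrak m^\kappa$, so (5.3) still holds.

Put
$$w_0=\frac1{|\Gamma|}\sum_\gamma c_\gamma\in1+p^{-1}\mathfrak m^{2\kappa}.$$
Then $v_{1/2}(w_0-1)>0$ and $v_{1/2}(\partial w_0)>-1$. By (5.4),
$$c_\gamma\,\gamma(w_0)\equiv w_0\pmod{p^{-1}\mathfrak m^d}.\tag{5.5}$$

On the affinoid $v(u)\ge1/2$, define $\tau'=\tau-\partial w_0/w_0$, and let $\tau''$ be its average over $\Gamma$. By (5.4), (5.5) and Lemma 4.1(b),
$$v_{1/2}(\tau''-\tau')\ge \frac d{2p^2}-J-1\ge J+2 .$$
Moreover $\tau''$ is a power series in $u$ over $\mathcal O[1/p]$. It is homogeneous of degree $p-1$, and $v_{1/2}(\tau'')>-1$.

*Step 4: integrating.* Write $u\tau''=\sum_{i\ge1}a_iu^i$, and put $\Phi=\sum a_iu^i/i$, so that $\partial\Phi=\tau''$.

Each non-zero term $a_iu^i$ has degree zero, so $v(a_i)+i\rho_0$ is an integer. Since $v(a_i)\in\frac1{p-1}\mathbb Z$, this forces $i=t(p+1)/2$ for an integer $t\ge1$. The bound on $\tau''$ says $v(a_i)+(i-1)/2>-1$. Therefore
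$$v(a_i/i)+i\rho_0>-\frac12+\frac{t(p-1)}4-v(t)\ge0 .$$
The left side is an integer. So it is at least $1$, and it grows linearly in $i$.

Hence there is $\delta>0$, depending only on $p$, such that $\Phi$ has Gauss valuation at least $3/4$ on the disc $v(u)\ge\rho_0-\delta$. Since $3/4>1/(p-1)$, the exponential converges on that disc:
$$\exp\Phi=1+\sum_{i\ge1}z_iu^i,\qquad v(z_i)+i(\rho_0-\delta)>0 .$$
Let $w_1$ be its truncation in degrees at most $i_0=\lceil(J+3)/\delta\rceil$. Then $v_{\rho_0}(\exp\Phi-w_1)\ge J+3$, and so
$$v_{\rho_0}(\partial w_1-\tau''w_1)\ge J+2.$$

Put $w=w_0w_1$ and $q=i_0+1$. Then $p^qw\in R$. Since $\partial w-\tau w=w_0(\partial w_1-\tau'w_1)$, we have
$$v_{\rho_0}(w)=0,\qquad v_{\rho_0}(\partial w-\tau w)\ge J+2,\qquad v_{\rho_0}\big(c_\gamma\gamma(w)-w\big)>1 .$$

*Step 5: the contradiction.* Let
$$\xi=\sum_\gamma\gamma(p^qw\sigma)=\Big(p^q\sum_\gamma c_\gamma\gamma(w)\Big)\sigma .$$
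As $v(|\Gamma|)=1$, the coefficient of $\sigma$ has $\nu=\kappa(q+1)$. Since $q=O(J)$, our assumption on $d/J$ gives $\kappa(q+2J+2)<d$. By (5.1),
$$\operatorname{ord}(p^{2J}\xi)=N-\kappa(q+2J+1).$$
On the other hand, $\mathcal D\xi$ is the trace of $p^{q+J}(\partial w-\tau w)\sigma$. So
$$\operatorname{ord}(\mathcal D\xi)\le N-\kappa(q+2J+2).$$
This contradicts (5.2). Hence $d\le CJ$, which proves the theorem. ∎

## 6. Bounding the larger sphere

Put
$$M=2v(n+1)+5,\qquad k=\kappa M,\qquad s=4k(k+1).$$

**Theorem 6.1.** *We have $m<p^{s+1}(n+2)$. In particular $\log m\le C(\log n)^2$.*

Throughout this section we assume $m\ge p^{s+1}(n+2)$, and we derive a contradiction. Let $Z=Z(P)$ and $\bar P=P/Z\cong C_p\times C_p$.

### The first $k$-invariant

In degrees at most $m$, the module $\tilde H_G^*(\tilde X)$ is free over $H^*(G)$ on an integral Thom class of degree $n+1$. The total Steenrod power multiplies this class by some $W\in H^*(G)$. Let $\zeta\in H^{n+1}(G)$ be the Euler class.

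The $p+1$ maximal subgroups $E$ of $P$ are elementary abelian. By Lemma 2.1, $f_E=\zeta|_E$ is a non-zero form, and it divides its total Steenrod power. By Serre [Se], it is a product of linear forms over $\mathbb F$.

Since $f_V$ is $\Gamma$-invariant, it is a scalar multiple of $L^a$, where
$$n+1=2(p+1)a .$$
Let $z$ generate $H^2(Z)$. For each $E$, the restriction $W|_Z$ equals $(1+z^{p-1})^i$, where $i$ is the number of linear factors of $f_E$ that are non-zero on $Z$. Taking $E=V$ gives $i=pa$.

Now $P$ permutes the $p$ non-central subgroups of order $p$ of $E$ transitively. Writing $E=Z\times D$, with $x$ the polynomial generator for $D$, we conclude that
$$f_E=c_E\,x^a(z^p-x^{p-1}z)^a,\qquad c_E\ne0.\tag{6.1}$$
The element $-1\in\Gamma$ acts with determinant $-1$ on any $E\ne V$. So $a$ is even.

### A truncated resolution

Let $X'=\Sigma\tilde X$ and $n'=n+2$. This is a pointed $P$-space containing a fixed circle. Through degree $m$ it has the cohomology of the odd sphere $S^{n'}$.

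Let $\mathbb A$ be the Bousfield–Kan monad [BK], which sends a simplicial set to its affine span over $\mathbb F$. Let $\mathrm P_m$ be the Postnikov section functor. Define the cosimplicial $P$-space
$$K^j=\mathrm P_m\mathbb A^{j+1}X' .$$
Each $K^j$ is a finite product of mod $p$ Eilenberg–Mac Lane spaces.

**Lemma 6.2.**

*(a) The fibration $(K^j)_{hP}$ over the classifying space of $P$ is trivial.*

*(b) We have $\pi_j\tilde H^*(K^\bullet)=0$ for $0<j\le s$, and $\pi_0\tilde H^*(K^\bullet)=\Sigma^{n'}\mathbb F$.*

*Proof.* (a) Suppose that $H_P^i(Y)\to H^i(Y)$ is onto for $i\le m$. This holds for $Y=X'$. An invariant map $EP\times Y\to K(\mathbb F,i)$ extends affinely to $EP\times\mathbb AY$. So the fundamental classes of $\mathrm P_m\mathbb AY$ extend to its Borel construction, and they trivialize it. It follows that $\mathbb AY$ satisfies the same hypothesis, and we conclude by induction.

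(b) We use standard facts about the category $\mathcal U$ of unstable modules; see [Sc]. We first show that
$$\operatorname{Ext}_{\mathcal U}^j(\Sigma^i\mathbb F,\Sigma^t\mathbb F)=0\qquad\text{for }t>p^ji.\tag{6.2}$$
This is clear for $i=0$ or $j=0$. For $i>0$, the loop functor gives an exact sequence
$$\operatorname{Ext}^j(\Sigma^{i-1}\mathbb F,\Sigma^{t-1}\mathbb F)\to\operatorname{Ext}^j(\Sigma^i\mathbb F,\Sigma^t\mathbb F)\to\operatorname{Ext}^{j-1}(\Omega_1\Sigma^i\mathbb F,\Sigma^{t-1}\mathbb F).$$
The module $\Omega_1\Sigma^i\mathbb F$ is one-dimensional, in degree at most $pi-1$. So (6.2) follows by induction on $j$ and then on $i$.

Take a minimal projective resolution of $\Sigma^{n'}\mathbb F$, make it simplicial by the Dold–Kan correspondence, and apply the enveloping unstable algebra functor. This functor preserves simplicial weak equivalences, because the graded object of its word length filtration depends only on the underlying graded vector space. Since $n'$ is odd, we obtain a free simplicial resolution $B_\bullet$ of $H^*(S^{n'})$. By (6.2), $B_j$ is generated in degrees at most $p^jn'$.

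For an unstable algebra $B$, let $\Theta B$ be the unstable subalgebra generated by the elements of degree at most $m$. Let $\mathbb G$ be the free unstable algebra comonad. Then
$$H^*(K^\bullet)=\Theta\mathbb G^{\bullet+1}H^*(X')=\Theta\mathbb G^{\bullet+1}H^*(S^{n'}).$$
This has the same homotopy groups as $\Theta B_\bullet$. To see it, consider the bisimplicial object $\Theta\mathbb G^{i+1}B_j$. In one direction, $B_j$ is free. In the other, $\Theta\mathbb G^{i+1}$ factors through graded vector spaces, where $B_\bullet\to H^*(S^{n'})$ is a simplicial homotopy equivalence.

Finally, $\Theta B_j=B_j$ for $j\le s+1$, since $p^{s+1}n'\le m$. ∎

### Approximate fixed points

Put
$$\mathcal F^j=(K^j)^{hZ},\qquad Y_r=\Sigma^{-1}\operatorname{Tot}_r\Sigma^\infty\mathcal F^\bullet .$$
The $Y_r$ form a tower of $\bar P$-spectra. The fixed circle gives compatible maps $S^0\to Y_r$, whose effect in cohomology we again denote by $\epsilon$.

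**Lemma 6.3.** *Let $D\le\bar P$ have order $1$ or $p$, and let $1\le r\le s$. The image of $H_D^*(Y_{r-1})\to H_D^*(Y_r)$ is free over $H^*(D)$ on one generator $\theta_D$, of degree $2a$. These images map isomorphically to one another. If $|D|=p$, then $\theta_D$ restricts to a generator for the trivial group, and $\epsilon(\theta_D)\ne0$.*

*Proof.* By Lemma 6.2(a), each $\tilde H_Z^*(K^j)$ is free over $H^*(Z)$, with quotient $\tilde H^*(K^j)$. Filter by degree in $H^*(Z)$ and use Lemma 6.2(b). We find that $\pi_j\tilde H^*_Z(K^\bullet)=0$ for $0<j\le s$, and that $\pi_0$ is free on one generator of degree $n'$.

This $\pi_0$ agrees with $\tilde H^*_Z(X')$ through degree $m$. So its generator is killed by the Bockstein, and the total Steenrod power multiplies it by $(1+z^{p-1})^{pa}$. Thus
$$\pi_0\tilde H_Z^*(K^\bullet)\cong\Sigma^{2a+1}z^{pa}H^*(Z).$$

We now use Lannes' functor $\operatorname{Fix}$ [La, §4]. It is exact, it kills finite modules, and it sends $\Sigma^iH^*(Z)$ to $\Sigma^i\mathbb F$. For a finite product $K$ of mod $p$ Eilenberg–Mac Lane spaces with trivial Borel fibration, the natural map $\operatorname{Fix}H_Z^*(K)\to H^*(K^{hZ})$ is an isomorphism. Hence
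$$\pi_j\tilde H^*(\mathcal F^\bullet)=0\quad(0<j\le s),\qquad \pi_0\tilde H^*(\mathcal F^\bullet)=\Sigma^{2a+1}\mathbb F .$$

If $|D|=p$, its preimage in $P$ is a product $E=Z\times D$. By Lemma 6.2(a), the fibration $(\mathcal F^j)_{hD}$ is then trivial. The same filtration argument shows that $\pi_j\tilde H^*_D(\mathcal F^\bullet)$ vanishes for $0<j\le s$, and that $\pi_0$ is free on a lift of the generator above.

In the spectral sequence for $\operatorname{Tot}_r$, the page $E^2$ consists of $\pi_0$ and of the cycles in simplicial degree $r$. These cycles become boundaries at stage $r+1$. This proves the statements about images.

Finally, the Thom class of $X'$ extends to $K^0$. Evaluation gives a class in
$$\tilde H_E^*(\mathcal F^0)=H^*(Z)\otimes\tilde H^*_D(\mathcal F^0)$$
that restricts on the fixed circle to the suspension of $f_E$. By (6.1), the coefficient of $z^{pa}$ shows that $x^a\in\epsilon H_D^{2a}(Y_0)$. Hence $\epsilon(\theta_D)\neq0$. ∎

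We normalize all the $\theta_D$ so that they restrict to the same generator $\theta_1$.

From now on, $S$ and $L$ refer to the group $\bar P$. Let $U$ be the sum of $M$ copies of the reduced regular complex representation of $\bar P$. Its unit sphere $\mathcal B$ is a $\bar P$-CW-complex of dimension $2k-1$, with isotropy groups of order at most $p$. Every subgroup of order $p$ has fixed points on $\mathcal B$, and
$$H_{\bar P}^*(\mathcal B)=H^*(\bar P)/(L^{(p-1)M}).$$
Put $\mathcal H_r=H^*_{\bar P}(\mathcal B_+\wedge Y_r)$.

**Lemma 6.4.** *There is $\theta\in\mathcal H_{2k}^{2a}$ with the following properties.*

*(a) For $2k\le r\le s-2k$, the image of $\mathcal H_r\to\mathcal H_{r+2k}$ lies in $H^*_{\bar P}(\mathcal B)\,\theta$.*

*(b) The class $\epsilon(\theta)$ is represented by a form $\eta\in S$ of degree $a$, prime to $L$.*

*Proof.* The compatible classes $\theta_D$ define a class over the $1$-skeleton of $\mathcal B$, at stage $1$. For $i\ge1$, the obstruction to extending it over an $(i+1)$-cell lies in some $H_D^{2a-i}(Y_r)$. By Lemma 6.3 it dies at the next stage. This gives $\theta$.

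(a) For subcomplexes of $\mathcal B$, consider the cohomology of the cone of multiplication by $\theta$ on cochains. On a cell with stabilizer $D$, this cohomology is a shift of
$$H_D^*(Y_r)/H^*(D)\theta_D,$$
and it maps to zero at the next stage. The skeletal filtration of $\mathcal B$ has $2k$ layers. So $2k$ consecutive maps compose to zero on the cohomology of the cone over $\mathcal B$. This is (a).

(b) Put $\eta=\epsilon(\theta)$. By Lemma 6.3, it has non-zero restriction to every subgroup $D$ of order $p$. By (a), $Q_0\eta=\lambda\eta$ for some $\lambda\in H^1(\bar P)$. Restricting to all the $D$ gives $\lambda=0$.

Write $\eta=\eta_0+\omega_1\omega_2\eta_1$, with $\eta_0,\eta_1$ polynomial. Then $x$ and $y$ both kill $\eta_1$ in $S/(L^{(p-1)M})$, so $\eta_1=0$ there. Since $\eta_0$ is non-zero on every $D$, it is prime to $L$. ∎

*Proof of Theorem 6.1.* Put $\mathfrak a=(L^{(p-1)M},\eta)$. For $0\le i\le2k$, let $T_i$ be the cofibre of
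$$\mathcal B_+\wedge\operatorname{fib}\big(S^0\to Y_{2k(i+1)}\big)\longrightarrow S^0 .$$
There are cofibre sequences
$$\mathcal B_+\wedge Y_{2k(i+1)}\to T_i\to S^U .$$
The Euler class of $U$ is not a zero divisor. So these give a short exact sequence in cohomology, mapping to that of $\mathcal B_+\to S^0\to S^U$.

By Lemma 6.4, the map $\epsilon:\mathcal H_r\to H^*_{\bar P}(\mathcal B)$ has image $(\eta)$ for $2k\le r\le s-2k$. Since $\eta$ is not a zero divisor, its kernel dies $2k$ stages later. As $s=2k(2k+2)$, the $T_i$ therefore form an $\mathfrak a$-tower of length $2k$.

The generators of $\mathfrak a$ have the even degrees $k$ and $a$. Apply Proposition 3.1(a), using the Thom class of $U$. Then $e_1$ is the Euler class of $U$. Its image in $R$ is the $M$-th power of the product of the non-zero torsion points, which is $p^M$ times a unit. By (4.1),
$$\pi(r_je_2)\in(p^M,\pi e_2)+\mathfrak m^{a+k}=(p^M,\pi e_2)\qquad\text{for all }j .$$

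Take $J=v(a)+4$. Since $v(a)=v(n+1)$, we have $M=2v(a)+5$ and $p^J\ge\kappa M$. Lemma 4.3 now gives
$$2v(a)+5=M\le J+v(a)=2v(a)+4,$$
which is a contradiction. Hence $m<p^{s+1}(n+2)$. The second assertion follows because $s\le C(\log n)^2$; note that $n\ge3$. ∎

## 7. The Main Result

We now drop the standing assumptions on $G$.

**Theorem 7.1.** *For each odd prime $p$ there is an integer $N_p$ with the following property. Let $G$ be a finite group that $p'$-involves $\mathrm{Qd}(p)$. If $G$ acts freely on a finite-dimensional $G$-CW-complex with the $\mathbb Z_{(p)}$-cohomology ring of $S^n\times S^m$, where $n,m\ge1$, then $n,m\le N_p$.*

*Proof.* We may assume $n\le m$, and we pass to a subgroup as in Section 2. Theorems 5.1 and 6.1 give
$$n\le C\log m\le C^2(\log n)^2 .$$
So $n$ is bounded in terms of $p$. Theorem 6.1 then bounds $m$. ∎

**Theorem 7.2.** *For a finite group $G$, the following are equivalent.*

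1. *For infinitely many pairs $(n,m)$ of positive integers, $G$ acts freely on a finite complex homotopy equivalent to $S^n\times S^m$.*
2. *The same holds with finite-dimensional complexes.*
3. *$G$ has rank at most two, and does not $p'$-involve $\mathrm{Qd}(p)$ for any odd prime $p$.*
4. *$G$ acts on a finite complex homotopy equivalent to a sphere, with all isotropy groups of rank at most one.*

*Proof.* Clearly (1) implies (2). By Heller's bound on the rank [He] and Theorem 7.1, (2) implies (3).

That (3) implies (4) is Swan's theorem [Sw] in rank at most one, and [HY1, Theorem A] in rank two.

Assume (4). Iterated joins give such actions on simply connected finite complexes $Y\simeq S^n$, with $n$ arbitrarily large. By [AS, Theorem 1.4], for a simply connected finite $G$-complex $Y$ with isotropy of rank at most one, there is a finite free $G$-complex homotopy equivalent to $Y\times S^m$ for some $m$. This gives (1). ∎

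The same condition decides whether free actions survive the addition of a coprime direct factor.

**Corollary 7.3.** *Let $G$ have rank at most two. Then $G$ satisfies the conditions of Theorem 7.2 if and only if, for every rank two group $K$ of odd order prime to $|G|$, the group $G\times K$ acts freely on a finite complex homotopy equivalent to a product of two spheres.*

*Proof.* Suppose $G$ satisfies (3). The group $\mathrm{Qd}(p)$ is directly indecomposable and has even order, so $G\times K$ also satisfies (3).

Conversely, suppose $G$ $p'$-involves $\mathrm{Qd}(p)$. Choose primes $q>\max\{N_p,|G|\}$ and $\ell\equiv1\pmod q$. Let $K=(C_\ell\times C_\ell)\rtimes C_q$, with $C_q$ acting by non-trivial scalars. Suppose $G\times K$ acts freely on a finite complex homotopy equivalent to $S^n\times S^m$, with $n\le m$. Then $K$ acts trivially on cohomology. By Lemma 2.1 at the prime $\ell$, there is a non-zero $C_q$-invariant form of degree $(n+1)/2$. So $q$ divides $(n+1)/2$, which contradicts $n\le N_p$. ∎

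To close, we record what the proofs depend on. Theorem 7.1 uses Drinfeld's regularity theorem, Lannes' functor $\operatorname{Fix}$, Serre's description of Steenrod closed principal ideals, and standard facts about $\mathrm{BP}$, unstable modules and local cohomology. It does not use the non-existence theorems of [Ün] and [OY]. The existence half of Theorem 7.2 is earlier work [Sw, AS, Ja, HY1].
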